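\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Finiteness of spectral data for CMC tori]
{The Finiteness of Spectral Data for Constant Mean Curvature Tori
of Bounded Area in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Constant mean curvature (CMC) tori in $\R^3$ are encoded by hyperelliptic
spectral curves subject to transcendental periodicity conditions, and the
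curves meeting these conditions have been expected to form a totally
disconnected set. We prove this in every spectral genus and with no
genericity assumption. In fact we prove that only finitely many spectral
curves arise from tori of mean curvature one whose area is below a given
bound. It follows that these tori form a smoothly compact set modulo
translations, that the areas of CMC tori form a discrete set, and that
every continuous deformation of a CMC torus is isospectral.
\end{abstract}

\section{Introduction}

Soon after Wente \cite{Wen86} found immersed tori of constant mean
curvature (CMC) in $\R^3$, all such tori were described by
algebro-geometric data \cite{PS89,Hit90,Bob91}. These consist of a
hyperelliptic curve, called the spectral curve, together with a line
bundle on it. The line bundle may be moved freely in a compact real
torus, and this gives the isospectral deformations of the surface. The
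curve on the other hand must satisfy periodicity conditions, which require
certain abelian integrals to be integers. Ercolani, Kn\"orrer and
Trubowitz \cite{EKT93} and Jaggy \cite{Jag94} showed that they can be
satisfied in every genus $g\ge2$.

There are as many periodicity conditions as there are parameters. One
therefore expects that the spectral curve of a CMC torus in $\R^3$ cannot
be deformed, in contrast with the situation in $S^3$, where the mean
curvature provides a further parameter \cite{KSS15}. The usual tool for
such questions is the theory of period preserving, or Whitham,
deformations \cite{GS95}. Carberry and Schmidt used it to study the
derivative of the period map and the closure of the set of spectral curves
of tori, both in $S^3$ \cite{CS16a} and in $\R^3$ \cite{CS16b}. For
$\R^3$ and $g=2$ this closure was determined in \cite{CKKS}. Hasse,
Ogilvie and Schmidt \cite{HOS26} have recently shown that the level sets
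of the period map are manifolds away from higher order common roots of two
polynomials attached to the curve. Results of this kind concern curves
which are generic in a suitable sense, and the curves of tori need not be
generic. That the spectral curves of CMC tori in $\R^3$ form a totally
disconnected set is accordingly recorded in \cite[Section~1]{HOS26} as a
belief.

Behind this lies a global question, namely whether tori of bounded area
can degenerate. Ferus, Leschke, Pedit and Pinkall \cite{FLPP01} proved
that the area bounds the genus of the spectral curve. This leaves open the
possibility that branch points collide or escape, that the conformal type
diverges, or that the surfaces break up into spheres. All three occur for
doubly periodic solutions of the Gauss equation with bounded area per
period, as one sees from Delaunay surfaces with small necks. Blow-ups of
sequences of tori have been studied by Carberry, Klein and Schmidt
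\cite{CKS}.

We answer both questions in Theorem~\ref{theorem:main}. For each $A>0$,
the immersed tori in $\R^3$ with mean curvature one and area at most $A$
have only finitely many spectral curves, conformal types and areas. They
form a smoothly compact set modulo translations and reparametrisations, so
that the curvature of a CMC torus is bounded in terms of its area. In
particular the spectral curves of all CMC tori form a countable, and hence
totally disconnected, set. No assumption is made on the spectral genus, on
common roots, or on the smoothness of the spectral curve.

The proof has a local and a global part. An infinitesimal period
preserving deformation determines a polynomial $Q$ of degree two. We take
this polynomial, and the use of its zeros at the Sym points, from
\cite{CS16a}; see also \cite{CS16b,HOS26}. Along a family of tori in
$\R^3$ it has a zero of order three and so vanishes. In
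Lemma~\ref{lemma:rigid} we deduce that the family is constant, whatever
the common roots may be. Abelian integrals are definable in an o-minimal
structure, and so in Lemma~\ref{lemma:finite} we conclude that only
finitely many curves satisfy the periodicity conditions with bounded
integers.

The global part is to bound these integers by the area, uniformly in the
conformal type. Lemma~\ref{lemma:energy} expresses the area as the squared
$L^2$ norm of a holomorphic differential on one half of the spectral
curve, divided by a factor which is large when the torus is long. For long
tori this is not enough, and we use the closing conditions a second time
in Lemma~\ref{lemma:circle}. Together these give a pointwise bound on the
differential in Lemma~\ref{lemma:pointwise}, from which we obtain the
bound on the integers in Lemma~\ref{lemma:periods}. The general plan of
controlling integral classes by a norm and then invoking tameness is
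familiar from the study of Hodge loci \cite{CDK95,BKT20}.

Section 2 recalls the spectral data of a CMC torus and Section 3 contains
the theorem and its proof. The argument gives no explicit bound for the
number of curves or for the curvature, and it would be interesting to have
one.

\section{The Spectral Curve Description}

By a \emph{CMC torus} we mean an immersion $f$ of a two-dimensional torus
into $\R^3$ with mean curvature one. It is allowed to cover another such
immersion. Its Hopf differential is holomorphic and not identically zero,
and so has no zeros. We may therefore identify the torus with $\C/\Lambda$
in such a way that, with $z=x+iy$, the fundamental forms are
\[
4e^{2u}(dx^2+dy^2)\quad\text{and}\quad
4(e^{2u}-1)\,dx^2+4(e^{2u}+1)\,dy^2 .
\]
The Gauss equation reads $\Delta u+8\sinh 2u=0$, and integrating it gives
\begin{equation}\label{eq:area}
\area(f)=4\int_{\C/\Lambda}e^{2u}\,dx\,dy
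=4\int_{\C/\Lambda}e^{-2u}\,dx\,dy .
\end{equation}
Put $J=\diag(1,-1)$. The Gauss equation says that for each
$\zeta\in\C^\times$ the form
\[
\alpha_\zeta=\tfrac12(u_z\,dz-u_{\bar z}\,d\bar z)J
+\zeta\begin{pmatrix}0&e^{u}\\ e^{-u}&0\end{pmatrix}dz
-\zeta^{-1}\begin{pmatrix}0&e^{-u}\\ e^{u}&0\end{pmatrix}d\bar z
\]
is flat. Let $F_\zeta$ solve $dF_\zeta=F_\zeta\alpha_\zeta$ with
$F_\zeta(0)=1$. It takes values in $SU(2)$ when $|\zeta|=1$. Identify
$\R^3$ with $\mathfrak{su}(2)$, the squared length being the determinant.
Then up to an isometry the normal and the immersion are given by the
Sym--Bobenko formula
\begin{equation}\label{eq:sym}
N=iF_1JF_1^{-1},\qquad
f=i\,(\partial_\zeta F_\zeta)F_\zeta^{-1}\big|_{\zeta=1}-\tfrac12N .
\end{equation}
For $\gamma\in\Lambda$ define the monodromy by
$F_\zeta(z+\gamma)=M_\gamma(\zeta)F_\zeta(z)$. The periodicity of $f$
gives the closing conditions
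\begin{equation}\label{eq:closing}
M_\gamma(\zeta)=\pm1+O\bigl((\zeta-1)^2\bigr).
\end{equation}
Since $M_\gamma(-\zeta)=JM_\gamma(\zeta)J$, the eigenvalues depend only on
$\lambda=\zeta^2$.

We use the following consequences of the fact that $u$ is of finite type
\cite{PS89,Hit90,Bob91}. There is a smooth compact hyperelliptic curve
\[
X:\quad \nu^2=\lambda\,a(\lambda),
\]
where $a$ is monic of degree $2g$. Its roots are simple and nonzero, lie
off the unit circle, and are permuted by
$\lambda\mapsto\bar\lambda^{-1}$. If the spectral curve is singular then
$X$ is its normalisation. Write $P_0,P_\infty$ for the points over
$\lambda=0,\infty$, and $X^\circ=X\setminus\{P_0,P_\infty\}$. The
eigenvalues of the $M_\gamma$ on a common eigenline are nowhere vanishing
holomorphic functions $\mu_\gamma$ on $X^\circ$. The hyperelliptic
involution $\sigma$, and the antiholomorphic involution $\rho$ which fixes
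the points over $|\lambda|=1$, act by
\[
\mu_\gamma\circ\sigma=\mu_\gamma^{-1},\qquad
\mu_\gamma\circ\rho=\bar\mu_\gamma^{-1}.
\]
The eigenlines extend holomorphically over $P_\infty$, where $1/\zeta$ is
a local parameter. More precisely, near $P_\infty$ there is a row vector
$\psi$ with $d\psi=\psi\alpha_\zeta$ and
$\psi(z+\gamma)=\mu_\gamma\psi(z)$ which is proportional to $(1,e^um)$.
Here $m$ is $\Lambda$-periodic in $z$, holomorphic in $1/\zeta$, and equal
to $1$ at $P_\infty$. Finally, the area estimate of
\cite[Section~6]{FLPP01} gives an absolute constant $c>0$ with
\begin{equation}\label{eq:genus}
\area(f)\ge c\,g^2 .
\end{equation}

We shall need two terms of the expansion of $\mu_\gamma$. The first
component $\psi_1$ of $\psi$ satisfies
\[
d\log(e^{u/2}\psi_1)=(u_z+\zeta m)\,dz-\zeta^{-1}e^{2u}m\,d\bar z .
\]
The coefficient of each power of $\zeta$ is a closed $\Lambda$-periodic
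form, which has the same periods as its mean value. Writing
$\langle e^{2u}\rangle$ for the mean of $e^{2u}$, and using that
$d\log\mu_\gamma$ is odd under $\sigma$, we find
\begin{equation}\label{eq:expansion}
d\log\mu_\gamma=d\Bigl(\gamma\zeta+
\bigl(c_0\gamma-\langle e^{2u}\rangle\bar\gamma\bigr)\zeta^{-1}
+O(\zeta^{-3})\Bigr)
\end{equation}
for a constant $c_0$ independent of $\gamma$.

Choose a reduced basis $\gamma_1,\gamma_2$ of $\Lambda$. Thus
$\tau=\gamma_2/\gamma_1$ satisfies
\[
|\re\tau|\le\tfrac12,\qquad|\tau|\ge1,\qquad
L:=\im\tau\ge\tfrac{\sqrt3}2 .
\]
Write $\mu_j=\mu_{\gamma_j}$. By \eqref{eq:expansion} and the two
symmetries,
\begin{equation}\label{eq:theta}
d\log\mu_j=\Theta_j:=\frac{b_j(\lambda)}{\nu}\frac{d\lambda}{\lambda},
\qquad j=1,2,
\end{equation}
with polynomials $b_j$ of degree $g+1$. We call $(a,b_1,b_2)$ the
\emph{spectral data} of $f$. The leading coefficient of $b_j$ is
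$\gamma_j/2$, up to a common sign, so the spectral data determine
$\Lambda$.

\section{Spectral curves of constant mean curvature tori of bounded area}

We begin by collecting the properties of the spectral data which do not
involve the real structure. For a polynomial $a$, let $E_a$ be the set
consisting of its roots and the Sym point $\lambda=1$.

\begin{definition}
Let $\mathcal P^g$ be the set of triples $(a,b_1,b_2)$ of complex
polynomials with $\deg b_j\le g+1$ such that:
\begin{enumerate}
\item[(P1)] $a$ is monic of degree $2g$, with simple roots different from
$0$ and $1$. Moreover $\deg b_1=g+1$, $b_1(0)\ne0$, and $b_2/b_1$ takes
different values at $0$ and $\infty$.
\item[(P2)] $b_1(1)=b_2(1)=0$.
\item[(P3)] The integrals of the forms $\Theta_1,\Theta_2$ of
\eqref{eq:theta}, along any path in $X^\circ$ with both ends over $E_a$,
lie in $\pi i\Z$.
\end{enumerate}
\end{definition}

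The spectral data of a CMC torus belong to $\mathcal P^g$. Indeed
$b_2/b_1$ equals $\tau$ at $\infty$ and $\bar\tau$ at $0$. By
\eqref{eq:closing} we have $\mu_j=\pm1+O((\lambda-1)^2)$, which gives
(P2). As also $\mu_j=\mu_j^{-1}$ at the roots of $a$, we obtain (P3).

\begin{theorem}\label{theorem:main}
Let $A>0$.
\begin{enumerate}
\item[(a)] The CMC tori in $\R^3$ of area at most $A$ have only finitely
many spectral data. In particular they have only finitely many conformal
types and areas.
\item[(b)] Every sequence of such tori has a subsequence which, after
translations and reparametrisations, converges smoothly to a CMC torus.
Their principal curvatures are bounded by a constant depending only on
$A$.
\end{enumerate}
\end{theorem}

\begin{proof}
Definition~\ref{definition:K} below singles out subsets
$\mathcal P^g_K\subset\mathcal P^g$, for $K>0$, with the following
properties.
\begin{enumerate}
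\item[(I)] Each $\mathcal P^g_K$ is finite (Lemmata~\ref{lemma:rigid}
and~\ref{lemma:finite}).
\item[(II)] There is a $K$, depending only on $A$, such that the spectral
data of every CMC torus of area at most $A$ lie in some $\mathcal P^g_K$
(Lemma~\ref{lemma:periods}).
\end{enumerate}
By \eqref{eq:genus} only finitely many $g$ occur, so there are finitely
many spectral data. They determine $\Lambda$ and, by
Lemma~\ref{lemma:energy}, the area. This proves (a).

For (b) we may assume that all terms of the sequence have the same
spectral data, and hence the same lattice. By Lemma~\ref{lemma:u} the
functions $u$ are uniformly bounded. Elliptic estimates for the Gauss
equation then bound all derivatives of $u$, and so those of $F_1$ and $f$.
The Arzel\`a--Ascoli theorem gives a smoothly convergent subsequence of
translates. The limit is an immersion because $u$ is bounded below. The
principal curvatures are $1\pm e^{-2u}$, so the last assertion also
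follows from (a) and Lemma~\ref{lemma:u}.
\end{proof}

\begin{corollary}
The spectral curves of CMC tori in $\R^3$ form a countable, and hence
totally disconnected, set. The areas of CMC tori form a closed discrete
subset of $\R$. In a continuous one-parameter family of CMC tori the
lattice, the area and the eigenvalues of the monodromy are constant.
\end{corollary}

\begin{proof}
The first two statements are immediate from (a). In a continuous family
the area is locally bounded. So locally the lattice, the area and the
traces of the $M_\gamma$ vary continuously in finite sets.
\end{proof}

We turn to (I), whose local part is the following.

\begin{lemma}\label{lemma:rigid}
Every $C^1$ path in $\mathcal P^g$ is constant.
\end{lemma}

\begin{proof}
Let $s$ be the parameter of the path and $X_s$ the corresponding curve. We
work near a fixed value $s_0$. The integrals in (P3), among which are all
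periods, are continuous in $s$ and therefore constant. Put
\[
q_j(P)=\tfrac12\int_{\sigma P}^{P}\Theta_j,
\qquad\text{so that}\qquad dq_j=\Theta_j .
\]
The branches of $q_j$ differ by constants independent of $s$. Hence the
derivative $\dot q_j$ with respect to $s$, at fixed $\lambda$, is a single
valued meromorphic function which is odd under $\sigma$. The form
\[
\Omega=\dot q_1\Theta_2-\dot q_2\Theta_1
\]
is even, and so is a rational form in $\lambda$.

Near a root $\eta$ of $a$, the function $q_j$ is a constant independent of
$s$ plus $\sqrt{\lambda-\eta}$ times a holomorphic function of $\lambda$.
Thus $\dot q_j+\dot\eta\,\partial_\lambda q_j$ is holomorphic on $X_s$,
and the polar terms of $\Omega$ at $\eta$ cancel. At $\lambda=0$ we have
$\dot q_j=O(\lambda^{-1/2})$ and $\Theta_j=O(\lambda^{-3/2})\,d\lambda$,
and similarly at $\infty$. It follows that
\[
\Omega=Q(\lambda)\,\frac{d\lambda}{\lambda^2}
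\qquad\text{with}\qquad\deg Q\le2 .
\]
By (P2) and (P3), near $\lambda=1$ each $q_j$ is a constant independent of
$s$ plus $O((\lambda-1)^2)$. So $\dot q_j$ vanishes there to second order
and $\Theta_j$ to first order. Therefore $Q$ has a zero of order three,
and $\Omega=0$ for all $s$.

Near $P_\infty$ choose the branches of $q_j$ which are odd under $\sigma$.
Then $1/q_1$ is a local parameter and $q_2=\Phi_s(q_1)$ for a meromorphic
germ $\Phi_s$. Differentiating this relation gives
$\Omega=-\dot\Phi_s(q_1)\Theta_1$. Thus $\Phi_s=\Phi$ does not depend on
$s$. Consider the meromorphic functions
\[
r=\Theta_2/\Theta_1,\qquad r'=dr/\Theta_1
\]
on $X_s$. By (P1), $r$ is not constant. Near $P_\infty$ they equal
$\Phi'(q_1)$ and $\Phi''(q_1)$. So the image of $(r,r')$ is an irreducible
plane curve independent of $s$. Let $Y$ be its normalisation and
$\pi_s:X_s\to Y$ the induced map. Then $\Theta_1$ and $\Theta_2$ are the
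pull-backs of the fixed forms $dr/r'$ and $r\,dr/r'$ on $Y$.

We claim that $\pi_s$ has degree one. Every point in the fibre through
$P_\infty$ is a pole of $\Theta_1$ at which $r=r(P_\infty)$. By (P1) the
only such point is $P_\infty$. A pole of order $n$ pulls back, at a point
of local degree $k$, to a pole of order $k(n-1)+1$. This equals two only
if $k=1$, which proves the claim.

Hence $\phi_s=\pi_s^{-1}\circ\pi_{s_0}$ is an isomorphism
$X_{s_0}\to X_s$ preserving $\Theta_1$ and $\Theta_2$. It is the only one,
since any such isomorphism preserves $r$ and $r'$. In particular
$\sigma\phi_s\sigma=\phi_s$. It also preserves $P_\infty$, which is the
pole where $r=\Phi'(\infty)$, and therefore $P_0$. So $\phi_s$ covers a
map $\lambda\mapsto c_s\lambda$. Comparing the leading terms of $\Theta_1$
at $P_\infty$ shows that $c_s$ is continuous in $s$. By (P2), $1/c_s$ is
one of the finitely many roots of the polynomial $b_1$ belonging to $s_0$.
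Thus $c_s=1$. Consequently $a$ is constant, and $b_1,b_2$ are constant up
to sign and hence constant.
\end{proof}

To measure the integers in (P3) we need specific paths. Suppose that $a$
has no root on the unit circle. Let $G_a\subset\C^\times$ be the union of
the unit circle and the radial segments joining it to the roots of $a$. We
regard $G_a$ as a graph whose vertices are the points of $E_a$ and their
radial projections to the circle. Its preimage $\Gamma_a\subset X^\circ$
is a graph with a number of edges bounded in terms of $g$. Call an edge
path in $\Gamma_a$ \emph{short} if it repeats no edge, and either is
closed or has both ends over $E_a$. The complement of $\Gamma_a$ in
$X^\circ$ is a union of punctured discs. So every path as in (P3) is
homologous to a sum of short paths.

\begin{definition}\label{definition:K}
Let $\mathcal P^g_K$ consist of those triples in $\mathcal P^g$ for which
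$a$ has no root on the unit circle and the integrals of $\Theta_1$ and
$\Theta_2$ along all short paths have modulus at most $K$.
\end{definition}

\begin{lemma}\label{lemma:finite}
The set $\mathcal P^g_K$ is finite.
\end{lemma}

\begin{proof}
We use two results from real geometry. The structure
$\R_{\mathrm{an},\exp}$ is o-minimal \cite{DM94}. An absolutely convergent
integral of a semialgebraic function depending on parameters is definable
in $\R_{\mathrm{an},\exp}$ as a function of these parameters \cite{CLR00}.

The triples satisfying (P1) and (P2), for which $a$ has no root on the
unit circle, form a semialgebraic set. The graphs $\Gamma_a$, with their
vertices and the points over $E_a$, form a semialgebraic family over it.
By semialgebraic triviality \cite[Chapter~9]{Dri98} the base splits into
finitely many semialgebraic pieces over which this family is trivial. On
each piece the real and imaginary parts of the integrals of $\Theta_j$
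along the edges are definable, by the result just quoted.

A triple lies in $\mathcal P^g_K$ precisely when the finitely many signed
sums of edge integrals which correspond to short paths all lie in the
finite set $\{t\in\pi i\Z:|t|\le K\}$. So $\mathcal P^g_K$ is definable.
By cell decomposition \cite[Chapter~7]{Dri98}, an infinite definable set
contains a non-constant $C^1$ path. This is excluded by
Lemma~\ref{lemma:rigid}.
\end{proof}

We now prove (II). Fix a CMC torus $f$ of area at most $A$. From here on
$C$ denotes positive constants depending only on $A$. In particular
$g\le C$. Let $X^+$ be the part of $X$ where $|\lambda|\ge1$, including
$P_\infty$. By \eqref{eq:expansion} the form
\[
\omega=\Theta_2-\tau\Theta_1
\]
is holomorphic on $X^+$. Its periods over closed cycles of $X^\circ$ lie
in $2\pi i(\Z+\tau\Z)$. The next lemma is a form of the residue formula
for the energy of a harmonic torus, for which see \cite{Hit90}.

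\begin{lemma}\label{lemma:energy}
We have $\displaystyle\frac i2\int_{X^+}\omega\wedge\bar\omega
=\pi L\area(f)$.
\end{lemma}

\begin{proof}
The function $\varphi=\log|\mu_2|-\tau\log|\mu_1|$ is single valued,
vanishes on $\partial X^+$, and satisfies
$\partial\varphi=\frac12\omega$. Hence
$\frac i2\omega\wedge\bar\omega=i\,d(\varphi\bar\omega)$. Since
$\bar\gamma_2-\tau\bar\gamma_1=-2iL\bar\gamma_1$, near $P_\infty$ we have
by \eqref{eq:expansion}
\[
\varphi=-iL\bar\gamma_1\bar\zeta+O(1),\qquad
\omega=d\bigl(2iL\langle e^{2u}\rangle\bar\gamma_1\zeta^{-1}
+O(\zeta^{-3})\bigr).
\]
Stokes' theorem gives
\[
\frac i2\int_{X^+}\omega\wedge\bar\omega
=\lim_{t\to\infty}i\oint_{|\zeta|=t}\varphi\bar\omega
=4\pi L^2|\gamma_1|^2\langle e^{2u}\rangle .
\]
The flat area of $\C/\Lambda$ is $L|\gamma_1|^2$, so the claim follows
from \eqref{eq:area}.
\end{proof}

\begin{lemma}\label{lemma:circle}
There is an absolute constant $C_0$ such that on $\partial X^+$
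\[
\dist(\arg\mu_1,\pi\Z)\le C_0A/L .
\]
\end{lemma}

\begin{proof}
The flat torus is swept out by closed geodesics parallel to $\gamma_1$,
and its width across them is $L|\gamma_1|$. By \eqref{eq:area} and the
Cauchy--Schwarz inequality, one of them satisfies
\[
\ell:=\oint(e^u+e^{-u})\,|dz|\le\sqrt{A/L}.
\]
All integrals below are taken along this loop, starting at a point $z_0$,
and the implied constants are absolute.

For $\zeta=e^{it}$ put $G=F_\zeta F_1^{-1}$. From the definition of
$\alpha_\zeta$ and \eqref{eq:sym} one computes
\[
\beta:=G^{-1}dG=F_1(\alpha_\zeta-\alpha_1)F_1^{-1}
=\tfrac12(\cos t-1)\,N\,dN+\sin t\;d(f+\tfrac12N).
\]
The last form is exact on the torus, and
$\oint N\,dN=\oint(N-N(z_0))\,dN=O(\ell^2)$. So
$\oint\beta=O(\ell^2)$, whilst $\oint\|\beta\|=O(\ell)$. As $G$ is
unitary, it follows that
\[
G(z_0)^{-1}G(z_0+\gamma_1)=1+\oint\beta+O(\ell^2)=1+O(\ell^2).
\]
By \eqref{eq:closing} the left side is conjugate to
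$\pm M_{\gamma_1}(\zeta)$. Therefore $\mu_1=\pm1+O(\ell^2)$, and
$|\mu_1|=1$.
\end{proof}

Write $\omega=R\,d\lambda$, where $R=(b_2-\tau b_1)/(\lambda\nu)$. It is
not identically zero, by Lemma~\ref{lemma:energy}. Let $S\subset\C$
consist of $0$ and the roots of $a$ and of $b_2-\tau b_1$, and put
$\delta(\lambda)=\dist(\lambda,S)$. Then $S$ has at most $C$ points, and
\begin{equation}\label{eq:R}
R=\text{const}\cdot\prod_{s\in S}(\lambda-s)^{m_s},\qquad
2m_s\in\Z,\qquad\sum_{s\in S}|m_s|\le C .
\end{equation}
So there is a $c_1\in(0,\frac18)$, depending only on $A$, such that for
$\lambda\notin S$ a branch of $R$ satisfies
$|R/R(\lambda)-1|\le\frac12$ on the disc of radius
$2c_1\delta(\lambda)$ about $\lambda$. For $|\lambda|\ge1$ let $D_\lambda$
be the open disc of radius $c_1\delta(\lambda)$ centred at
$\lambda+c_1\delta(\lambda)\lambda/|\lambda|$. It is contained in the
previous disc and lifts to $X^+$. A primitive $h$ of $\omega$ on
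$D_\lambda$ satisfies
$|h(\lambda')-h(\lambda'')|\ge\frac12|R(\lambda)|\,|\lambda'-\lambda''|$.
Thus $h$ is injective, and its image contains a disc of radius
\[
\varrho(\lambda)=\tfrac12c_1\delta(\lambda)|R(\lambda)| .
\]
In particular $D_\lambda$ contributes at least $\pi\varrho(\lambda)^2$ to
the integral in Lemma~\ref{lemma:energy}.

\begin{lemma}\label{lemma:pointwise}
For $|\lambda|\ge1$ and $\lambda\notin S$ we have
$|R(\lambda)|\le C/\delta(\lambda)$.
\end{lemma}

\begin{proof}
We must bound $\varrho=\varrho(\lambda)$. Lemma~\ref{lemma:energy} gives
$\varrho^2\le LA$, so we may assume that $\pi L\ge4C_0A$. The function
\[
v=\log|\mu_2|-\re\tau\,\log|\mu_1|+L\arg\mu_1
\]
has values in $\R/2\pi L\Z$ and satisfies $dv=\re\omega$. It therefore
extends smoothly to all of $X^+$. Call a value $t$ \emph{good} if
$\dist(t,\pi L\Z)>C_0A$. By Lemma~\ref{lemma:circle}, $v$ takes no good
value on $\partial X^+$. The good values form two intervals, each of
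length at least $\pi L/2$.

For a regular value $t$ let $w(t)=\int_{\{v=t\}}|\omega|$. This is the
integral of the closed form $\im\omega$ over the suitably oriented level
set. So by Stokes' theorem $w$ is constant on each of the two intervals.
The coarea formula and Lemma~\ref{lemma:energy} give
$\int w(t)\,dt=\pi L\area(f)$. Hence $w(t)\le2A$ for all good regular
values $t$.

Choose the primitive $h$ on $D_\lambda$ with $\re h\equiv v$. Suppose that
$\varrho>2C_0A$. Every interval of length $\varrho$ then contains a good
regular value. So the disc of radius $\varrho$ in $h(D_\lambda)$ has a
vertical chord at such a level, within distance $\varrho/2$ of its centre.
This chord has length at least $\varrho$ and is the image of an embedded
arc of the level set. Therefore $\varrho\le2A$.
\end{proof}

\begin{lemma}\label{lemma:periods}
The integrals of $\Theta_1$ and $\Theta_2$ along every short path have
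modulus at most $C$.
\end{lemma}

\begin{proof}
We first show that every edge $e$ of $\Gamma_a$ in $X^+$ satisfies
\begin{equation}\label{eq:edge}
\Bigl|\re\int_e\omega\Bigr|\le CL,\qquad
\Bigl|\im\int_e\omega\Bigr|\le C .
\end{equation}
Identify $e$ with its projection, which is a segment or an arc of the unit
circle. The part of $e$ in any disc of radius $t$ has length at most
$2\pi t$. Along any subarc avoiding a point $s$, the argument of
$\lambda-s$ changes by at most $2\pi$.

For $s\in S$ let $0=r_0<r_1<\dots<r_n$ be the distances from $s$ to the
points of $S$, and put $r_{n+1}=\infty$. We call the annuli
\[
W=\{2r_k<|\lambda-s|<r_{k+1}/2\},\qquad0\le k\le n,
\]
\emph{necks}. After removing finitely many points, $e$ falls into at most
$C$ subarcs, each of which lies either in a neck or in a set of the form
\[
\{\lambda:\ r_k/2\le|\lambda-s|=\delta(\lambda)\le2r_k\},\qquad k\ge1 .
\]
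By Lemma~\ref{lemma:pointwise} a subarc of the second kind has
$\int|\omega|\le C$.

Let $e'$ be a subarc in a neck $W$. On $W$ we have
$\frac12|\lambda-s|\le\delta(\lambda)\le|\lambda-s|$, and \eqref{eq:R}
gives
\[
R=\kappa(\lambda-s)^{p}\bigl(1+\varepsilon(\lambda)\bigr),\qquad
|\varepsilon(\lambda)|\le
C\Bigl(\frac{r_k}{|\lambda-s|}+\frac{|\lambda-s|}{r_{k+1}}\Bigr).
\]
Here $\kappa$ is a constant, $2p\in\Z$, and $\varepsilon$ is holomorphic
on $W$ with $C^{-1}\le|1+\varepsilon|\le C$. By
Lemma~\ref{lemma:pointwise}, $|\kappa|\,|\lambda-s|^{p+1}\le C$ on $e'$.
If $p\ne-1$, then summing a geometric series over dyadic annuli about $s$
gives $\int_{e'}|\omega|\le C$.

Suppose that $p=-1$, so that $|\kappa|\le C$. Then $R$ is single valued on
$W$, and so the circles about $s$ in $W$ lift to closed cycles. Their
common period is $2\pi i\kappa^*$ with $\kappa^*\in\Z+\tau\Z$. Computing
it on the circle through $\lambda\in W$, we find that
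$|\kappa^*|\le C|\kappa|\le C$ and
\[
\Bigl|R(\lambda)-\frac{\kappa^*}{\lambda-s}\Bigr|\le
\frac{C}{|\lambda-s|}
\Bigl(\frac{r_k}{|\lambda-s|}+\frac{|\lambda-s|}{r_{k+1}}\Bigr).
\]
The right side has integral at most $C$ over $e'$, again by a dyadic sum.
Hence
\begin{equation}\label{eq:neck}
\Bigl|\int_{e'}\omega-\kappa^*\int_{e'}d\log(\lambda-s)\Bigr|\le C .
\end{equation}
If $\kappa^*=0$ there is nothing more to prove. Otherwise
$|\kappa^*|\ge1$, because the basis is reduced, and so $\varrho\ge C^{-1}$
on $e'$. Take one point $\lambda\in e'$ for each power of two which occurs
as a value of $|\lambda-s|$ on $e'$. As $c_1<\frac18$, the discs
$D_\lambda$ belonging to these points are disjoint. By
Lemma~\ref{lemma:energy} there are at most $CL$ of them. So
$\log|\lambda-s|$ changes by at most $CL$ along $e'$, and \eqref{eq:neck}
gives $|\int_{e'}\omega|\le CL$. If $\kappa^*$ is real, then
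\eqref{eq:neck} also gives $|\im\int_{e'}\omega|\le2\pi|\kappa^*|+C\le C$.
If $\kappa^*$ is not real, then $L\le|\kappa^*|\le C$, and the same bound
follows from the previous one. This proves \eqref{eq:edge}.

Now take a short path, along which $\Theta_j$ has integral $\pi in_j$ with
$n_j\in\Z$. Replace each of its edges outside $X^+$ by its image under
$\rho$. Since $\rho$ fixes $\partial X^+$, the result is a path of at most
$C$ edges in $X^+$, which again is closed or has its ends over $E_a$. The
integrals along the new path are purely imaginary, and $\rho$ preserves
$\arg\mu_j$, so they are still $\pi in_j$. The integral of $\omega$ along
it is
\[
\pi i(n_2-\tau n_1)=\pi Ln_1+\pi i\,(n_2-n_1\re\tau).
\]
By \eqref{eq:edge} the real part gives $|n_1|\le C$, and then the
imaginary part gives $|n_2|\le C$.
\end{proof}

This establishes (II). The last ingredient in the proof of
Theorem~\ref{theorem:main} is the compactness of isospectral sets. This is
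well known for a fixed spectral curve, and we give a version which covers
all singular curves with the same normalisation at once.

\begin{lemma}\label{lemma:u}
The supremum of $|u|$ is bounded by a constant depending only on the
spectral data $(a,b_1,b_2)$.
\end{lemma}

\begin{proof}
Fix $z$, and let $M=F_\zeta(z)^{-1}M_\gamma(\zeta)F_\zeta(z)$ be the
monodromy based at $z$. The eigenprojection
\[
\Pi=\frac{M-\mu_\gamma^{-1}}{\mu_\gamma-\mu_\gamma^{-1}}
\]
is the same for $\gamma=\gamma_1$ and $\gamma=\gamma_2$. Its off-diagonal
entries are odd in $\zeta$. So $p_+=\zeta\Pi_{12}$ and
$p_-=\zeta\Pi_{21}$ are meromorphic functions on $X^\circ$. They have
poles only where $\mu_1^2=\mu_2^2=1$, and of order at most the vanishing
order of $\mu_1-\mu_1^{-1}$. There are finitely many such points, because
by \eqref{eq:expansion} and the symmetry $\rho$ we cannot have
$|\mu_1|=|\mu_2|=1$ near $P_\infty$ or $P_0$. These points and orders
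depend only on the spectral data, which determine the $\mu_j$ up to sign.

At $P_\infty$ the two eigenlines tend to the spans of $(1,\pm e^u)$. Hence
\[
p_\pm=\tfrac12e^{\pm u(z)}\zeta+O(1).
\]
By the reality condition $\Pi$ is bounded near $P_0$ as well. Thus $p_\pm$
lie in a finite dimensional space of meromorphic functions on $X$ which
depends only on the spectral data. On $\partial X^+$ the matrix $M$ is
unitary, so $\Pi$ is an orthogonal projection and $|p_\pm|\le1$. The
supremum over $\partial X^+$ is a norm on the subspace of functions having
no pole there. The coefficient of $\zeta$ at $P_\infty$ is a linear
functional on this subspace, and so $e^{u(z)}$ and $e^{-u(z)}$ are bounded
as claimed.
\end{proof}

\end{document}
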